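# Efficient Statistics from Samples Truncated to an Unknown Polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the mean and covariance of a $d$-variate normal distribution from samples truncated to an unknown intersection of $k$ halfspaces, without a membership oracle. If the set has constant mass, accuracy $\varepsilon$ is reached with $d^{O(1)}\,2^{(\log k)^{O(1)}}\,\tilde O(1/\varepsilon^2)$ samples, in time polynomial in that number. In all earlier algorithms the exponent of $d$ grows with $k$. The proof rests on a general result: if the truncation set has a one-sided polynomial approximation of degree $D$ at one fixed accuracy, then the parameters can be estimated to every accuracy from $(dD)^{O(D)}/\varepsilon^2$ samples.

## 1 Introduction

A sample is truncated when the observations outside a set $S$ are discarded and nobody records how many were lost. Recovering a normal distribution from such data is a problem that dates from Galton, Pearson and Fisher. Daskalakis, Gouleakis, Tzamos and Zampetakis [DGTZ18] solved it in high dimensions, given a membership oracle for $S$. They also showed that it has no solution when $S$ is unknown and arbitrary.

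In applications there is often no oracle, but the form of the selection rule is known. An applicant, a patient or a claim enters the data after passing a list of linear tests. Then $S$ is a *polytope*, by which we mean an intersection of $k$ halfspaces, bounded or not. Polynomially many samples suffice in this case [KTZ19], and the difficulty is computational.

The best known running times are $d^{O(\log k)\,\mathrm{poly}(1/\varepsilon)}$, due to Lee, Mehrotra and Zampetakis [LMZ24], and $d^{O(k)}/\varepsilon^2$, due to Vári-Kakas and Wiedmer [VW26]. Neither is polynomial when $k$ is unbounded. We remove both $k$ and $\varepsilon$ from the exponent of $d$.

**Theorem 1.** *For every $\alpha>0$ there is an algorithm with the following guarantee. Let $S\subseteq\mathbb R^d$ be an unknown intersection of $k$ halfspaces with mass at least $\alpha$ under an unknown $\mathcal N(\mu,\Sigma)$. Given $k$, $\varepsilon\in(0,1/4)$ and*
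$$N=(2d)^{C_\alpha}\cdot 2^{(\log k)^{O(1)}}\cdot\frac{\log^{O(1)}(1/\varepsilon)}{\varepsilon^2}$$
*samples truncated to $S$, the algorithm runs in time $N^{O(1)}$. With probability at least $99\%$ its output satisfies*
$$\|\Sigma^{-1/2}(\hat\mu-\mu)\|_2\le\varepsilon,\qquad \|I-\Sigma^{-1/2}\hat\Sigma\,\Sigma^{-1/2}\|_F\le\varepsilon. \tag{1}$$
*Here $C_\alpha$ depends only on $\alpha$, and the other exponents are absolute.*

The running time is therefore polynomial in $d/\varepsilon$ for up to $\exp((\log d)^{\Omega(1)})$ halfspaces. The sample size has the optimal dependence on $\varepsilon$, up to logarithms. For comparison, learning a polytope to constant accuracy from *labeled* examples of a *known* Gaussian takes time $\mathrm{poly}(d)+k^{O(\log k)}$ with Vempala's algorithm [Vem10].

Our proof gives $62$ for the exponent of $\log k$, which we have not tried to optimize. We treat $\alpha$ as a constant throughout. For fixed $k$, the algorithm of [VW26] has the better dependence on $\alpha$.

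The dependence on $\varepsilon$ comes from a result that does not need convexity. Write $\gamma=\mathcal N(\mu,\Sigma)$, and let $\nu$ be its truncation to $S$.

**Theorem 2.** *For every $\alpha>0$ there is $\delta>0$ such that the following holds. Let $S$ be an unknown measurable set with $\gamma(S)\ge\alpha$. Suppose that some polynomial $P^*\ge0$ of degree at most $D$ is at least $1$ outside $S$ and satisfies*
$$\mathbb E_\nu[P^*U^2]\le\delta\,\mathbb E_\gamma[U^2]\quad\text{for all polynomials $U$ of degree at most }4. \tag{2}$$
*Then, given $D$, estimates satisfying (1) with probability $99\%$ can be computed from $(2dD)^{O_\alpha(D)}/\varepsilon^2$ samples, in time polynomial in that number.*

The point is that $\delta$ does not depend on $\varepsilon$. By Cauchy–Schwarz, any polynomial upper bound on $\mathbf 1_{S^c}$ whose $L^2(\gamma)$ error is a small constant satisfies (2). Earlier methods based on approximation need error $\mathrm{poly}(\varepsilon)$, which puts $\varepsilon$ in the exponent of $d$.

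**Overview of the Techniques.** Theorem 2 is proved in Section 3 and Theorem 1 in Section 4.

For Theorem 2 we do not learn $S$ accurately. We search for an unnormalized Gaussian and a region $\{|P|\le 1/2\}$ on which the model and the data have the same low-degree moments. A mismatch has two sources: wrong parameters, and mass that the model places on the part of the region outside $S$. We cannot observe these separately. However, the first gives a direction of progress for the parameters, and the second gives a perceptron step for $P$. A suitable combination of the two always makes progress (Lemma 2). The approximation error $\delta$ enters only multiplied by the current parameter error, so that error can be halved again and again.

For Theorem 1 we must also find the relevant directions. Truncation lowers the variance along them, but this is invisible when $\Sigma$ is unknown. We grow a subspace $W$ of dimension at most $k$ until the remaining coordinates look like independent Gaussians to tests of *constant* degree. We then show that a convex truncation cannot imitate a Gaussian of smaller variance. If the total loss of variance is large, Ehrhard's inequality forces a discrepancy in the fourth moment. If it is bounded, the fibers of $S$ over $W$ have bounded surface area, and constant-degree polynomials detect their boundaries (Lemma 7). A linear form of the same inequality controls facets of arbitrarily small mass (Lemma 6). This lets us run the descent inside $W$.

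**Related work.** Kontonis, Tzamos and Zampetakis [KTZ19] began the study of unknown truncation sets. Their algorithm treats diagonal covariances. It was extended in [LMZ24] and, using nonnegative $L^1$ approximations, in [LMZ26]. Polynomial time is known for one halfspace and for axis-aligned boxes [LMZ24, LSSW26]. It is also known when the boundary of $S$ lies in the zero set of a constant-degree polynomial [VW26]. For statistical query algorithms, bounded surface area alone does not allow polynomial dependence on $1/\varepsilon$ [DKPZ24]. Diakonikolas, Iakovidis, Kane and Ma [DIKM26] learn polytopes from positive examples of any distribution that is smooth with respect to a Gaussian. Their dimension dependence is $d^{O(\log(k/\varepsilon))}$, with a matching statistical query lower bound in that model. Theorem 1 avoids this bound by using that the unknown distribution is exactly Gaussian.

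Several of our tools come from earlier work. The vectors of Section 4.2 are those of non-Gaussian component analysis [BKS+06]. Growing a subspace by reweighted moment tests follows [CKM21]. The loss of variance under convex truncation is used in [Vem10, DNS23], and its relation to dilations in [DNS22]. One-sided polynomials are used for reliable learning in [KT14]. The weight in Section 3 adapts the spectral filter of [DKK+16]. Lemma 3 extends an argument of Nazarov [Naz03, KOS08] from facets to ridges. Lemma 4 adapts a product construction of Braverman [Bra10]. The last step of Lemma 7 uses the variational argument of Courtade and Fathi [CF20].

## 2 Preliminaries

**Notation.** The letters $c,C$ denote positive constants that depend only on $\alpha$ and may change from line to line. We assume $\Sigma\succ0$, and $d\ge2$ without loss of generality. We write $\alpha^*=\gamma(S)$. The standard Gaussian measure is $\gamma_0$, and $\varphi,\Phi$ are the standard normal density and distribution function.

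For a function $f$, possibly vector-valued, $\|f\|_p$ is its $L^p(\gamma_0)$ norm and $\|f\|=\|f\|_2$. The projections $\Pi_{\le D}$ and $\Pi_{>D}$ split its Hermite expansion by degree. The noise operator is $T_\rho f(x)=\mathbb E[f(x')\mid x]$, where $x,x'$ are $\rho$-correlated standard Gaussians. We count arithmetic operations, and we compute eigenvectors and convex projections to sufficient inverse-polynomial precision.

### 2.1 Useful Gaussian Inequalities

Let $F$ be a polynomial of degree at most $D$, and let $L$ be a polytope. Its Gaussian surface area $\Gamma(L)$ is the integral of the standard Gaussian density over $\partial L$.

- **Hypercontractivity** [OD14]. We have $\|T_\rho f\|_{1+1/\rho^2}\le\|f\|$, and $\|F\|_p\le(p-1)^{D/2}\|F\|$ for $p\ge2$. In particular, a quadratic exceeds $t$ times its norm with probability at most $Ce^{-ct}$.
- **Anticoncentration** [CW01]. For $F\neq0$, $\gamma_0(|F|\le t\|F\|)\le CD\,t^{1/D}$.
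- **Noise sensitivity** [Led94, KOS08]. We have $\mathbb E(\mathbf 1_L(x)-\mathbf 1_L(x'))^2\le C\,\Gamma(L)\sqrt{1-\rho}$. Also, $\|\Pi_{>D}f\|^2\le\mathbb E|f(x)-f(x')|^2$ for every $f$ when $\rho=1-1/D$.
- **Ehrhard's inequality and isoperimetry** [Ehr83, Led94]. The function $\lambda\mapsto\Phi^{-1}(\gamma_0(\lambda L))$ is concave on $(0,\infty)$, and $\Gamma(L)\ge\varphi(\Phi^{-1}(\gamma_0(L)))$.
- **Brascamp–Lieb inequality** [BL76]. Under $\gamma_0$ conditioned on a convex set, $\operatorname{Var}f\le\mathbb E|\nabla f|^2$.

### 2.2 A Set of Comparable Gaussians

In coordinates where $\gamma$ is standard, the mean of $\nu$ has norm at most $C$. Its covariance is at least $cI$ and is within $C$ of $I$ in Frobenius norm [DGTZ18, Lemma 6]. Both of our algorithms first whiten the data, using its empirical mean and covariance. Afterwards,
$$|\mu|\le C,\qquad cI\preceq\Sigma\preceq CI,\qquad\|\Sigma-I\|_F\le C. \tag{3}$$

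For a polynomial $\theta$ of degree at most two, let $q_\theta$ be the measure $e^\theta\gamma_0$. For $B\ge1$, define the convex set
$$\Theta_B=\{\theta:\ \|\theta\|\le B,\ \ \nabla^2\theta\preceq(1-1/B)I\}.$$
After a rotation, $\theta=\theta_0+\sum_i b_ix_i+\sum_i\lambda_i(x_i^2-1)/2$. The logarithm of the total mass of $q_\theta$ is then
$$\theta_0+\frac12\sum_i\Big(\frac{b_i^2}{1-\lambda_i}-\lambda_i-\log(1-\lambda_i)\Big).$$
On $\Theta_B$ this is bounded in absolute value in terms of $B$ alone. Together with (3), the formula also shows that $\gamma/\alpha^*=q_{\theta^*}$ for some $\theta^*\in\Theta_B$, where $B$ depends only on $\alpha$. The same holds for the marginal of $\gamma/\alpha^*$ on any subspace. We fix this $B$ and write $\Theta=\Theta_B$.

**Lemma 1 (Change of Gaussian).** *Let $\theta,\theta'\in\Theta$, let $0\le f\le1$, and let $F$ have degree at most $D$, where $D\ge1$.*

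1. *$\int f\,dq_\theta\le C(\int f\,dq_{\theta'})^c$.*
2. *The $L^2(q_\theta)$ norm of $F$ is within a factor $C^D$ of $\|F\|$.*
3. *If $\int f\,dq_{\theta'}$ is at least a positive constant, then $\int f|F|\,dq_\theta\ge(CD)^{-D}\|F\|$.*

*The same statements hold for any other constant $B$.*

*Proof.* For $s=1/(6B^2)$ we have $\theta+s(\theta-\theta')\in\Theta_{2B}$. Hence $\int(dq_\theta/dq_{\theta'})^{1+s}dq_{\theta'}\le C$, and Hölder's inequality gives part 1.

Under any Gaussian, hypercontractivity and the Paley–Zygmund inequality show that $|F|$ is at least half its $L^2$ norm with probability at least $9^{-D}/2$. Transferring this event by part 1, in each direction, gives part 2.

In part 3, part 1 gives $\int f\,dq_\theta\ge c$. By anticoncentration and part 2, the set where $|F|<(CD)^{-D}\|F\|$ carries at most half of this mass. ∎

## 3 Gradient Descent over Gaussians and Inner Regions

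We work in a slightly more general setting, which Section 4 will need. The data distribution on $\mathbb R^n$ is $\nu=m\,q_{\theta^*}$, where $\theta^*\in\Theta$ and $m:\mathbb R^n\to[0,1]$ are unknown. A polynomial $P^*\ge0$ of degree at most $D$ satisfies (2), with $\gamma$ the normalization of $q_{\theta^*}$. For Theorem 2, $n=d$ and $m=\mathbf 1_S$. The proof has two steps.

1. In Section 3.1 we find a computable direction of progress towards $(\theta^*,P^*)$.
2. In Section 3.2 we follow it, halving the parameter error in every epoch.

### 3.1 A Direction of Progress

Fix a twice continuously differentiable $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1/4,1/4]$ and vanishes outside $[-1/2,1/2]$. Given $\theta\in\Theta$ and a polynomial $P$, put $g=\chi(P)$ and $Q=\theta^*-\theta$. The *residual*
$$R(F)=\int gF\,dq_\theta-\mathbb E_\nu[gF]$$
can be estimated from samples. It splits as $R=\mathrm{Out}-\mathrm{In}$, where
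$$\mathrm{Out}(F)=\int gF(1-m)\,dq_\theta,$$
$$\mathrm{In}(F)=\int gFm\,(dq_{\theta^*}-dq_\theta)=\int_0^1\!\!\int gFmQ\,dq_{\theta+sQ}\,ds.$$

**Lemma 2 (Progress).** *There are constants $c_1\in(0,1)$, $A$ and $\delta$ for which the following holds. Let $\|Q\|\le2\eta$ and $\mathbb E_\nu|P|\le3\delta$. Let $U$ maximize $R(U^2)$, up to an additive $\eta$, among polynomials of degree at most two and norm one. Put $w=1+U^2$, and suppose that*
$$\mathrm{Out}(w)\le\mathrm{Out}(wP^*)+\delta\eta. \tag{4}$$
*Then*
$$-\frac{R(Q)}{\eta^2}+A\,\frac{R(w(P^*-P))}{\eta}\ \ge\ c_1\frac{\|Q\|^2}{\eta^2}+\frac{\mathrm{Out}(w)}{\eta}-\frac{c_1}{8}. \tag{5}$$

*Proof.* Write $o=\mathrm{Out}(w)$. If $\delta\le1/24$, Markov's inequality gives $\mathbb E_\nu g\ge1/2$. Lemma 1(3), applied with $f=gm$, then gives $\mathrm{In}(Q)\ge c_1\|Q\|^2$.

For every unit quadratic $U'$, hypercontractivity and Lemma 1(2) give $|\mathrm{In}(U'^2)|\le C\eta$. So $\mathrm{Out}(U'^2)\le o+C\eta$, by the choice of $U$. Cauchy–Schwarz now gives
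$$\mathrm{Out}(|Q|)\le2\eta\sqrt{o\,(o+C\eta)}\le A'o\eta+c_1\eta^2/16$$
for a constant $A'$ that does not depend on $\delta$. Hence
$$-R(Q)/\eta^2\ge c_1\|Q\|^2/\eta^2-A'o/\eta-c_1/16. \tag{6}$$

We turn to the second term of (5). Since $P\le1/2$ wherever $g>0$, condition (4) gives $\mathrm{Out}(w(P^*-P))\ge o/2-\delta\eta$. Since $P^*\ge0$ and $1-e^{-Q}\le|Q|$,
$$\mathrm{In}(wP^*)\le\mathbb E_\nu[P^*w|Q|]\le\eta\,\mathbb E_\nu\big[P^*(1+U^2)(1+Q^2/\eta^2)\big]\le C\delta\eta.$$
The last step applies (2) to four squares.

The function $f=g|P|m$ takes values in $[0,1]$ and satisfies $\int f\,dq_{\theta^*}\le3\delta$. Cauchy–Schwarz and Lemma 1 therefore give $|\mathrm{In}(wP)|\le C\delta^c\eta$. Altogether,
$$R(w(P^*-P))/\eta\ge o/(2\eta)-C\delta^c. \tag{7}$$
Take $A=2A'+2$, and then take $\delta$ so small that $AC\delta^c\le c_1/16$. Adding $A$ times (7) to (6) proves (5). ∎

### 3.2 Analysis of the Descent – Proof of Theorem 2

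In this subsection $\Lambda$ denotes quantities of size $(2nD)^{O(D)}$. Let $\hat{\mathbb E}$ be the average over the sample, and define the convex set
$$\mathcal P=\{P:\ \deg P\le D,\ \ \|P\|\le(CD)^D,\ \ \hat{\mathbb E}|P|\le2\delta\}.$$

> **Algorithm 1.** Descent$(D,\varepsilon)$.
>
> Start with $\bar\theta=0$. For $\eta=B,B/2,\dots$, ending with the first $\eta\le\varepsilon$, run the following epoch.
> 1. Let $\mathcal X=\{(\theta/\eta,P):\theta\in\Theta,\ \|\theta-\bar\theta\|\le\eta,\ P\in\mathcal P\}$. Start at $(\bar\theta/\eta,0)$.
> 2. Repeat $T=\Lambda/\eta^2$ times. At the current point, estimate $R$ and compute $w$ as in Lemma 2, which is an eigenvector computation. Take a step along the estimate of the linear functional $V(\vartheta,F)=(-R(\vartheta)+A\,R(wF))/\eta$. Project onto $\mathcal X$.
> 3. Replace $\bar\theta$ by the average of the $T$ values of $\theta$.
>
> Return $\bar\theta$.

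**Proposition 1.** *With $\Lambda/\varepsilon^2$ samples and $\mathrm{poly}(\Lambda/\varepsilon)$ time, the following holds with probability $0.999$. Suppose that (4) is satisfied at every iteration with $\|Q\|\le2\eta$. Then the output has $\|\bar\theta-\theta^*\|\le\varepsilon$. Moreover, some iteration of the last epoch has $\|Q\|\le2\eta$, $\mathbb E_\nu g\ge1/2$ and $\mathrm{Out}(w)\le\eta$.*

*Proof.* We first bound the sampling error. Let $F$ be a monomial of degree $O(D)$, and let $\psi$ be a fixed Lipschitz function. With $N$ samples, symmetrization and the contraction principle give
$$\mathbb E\sup_{\|P\|\le(CD)^D}\big|(\hat{\mathbb E}-\mathbb E_\nu)[\psi(P)F]\big|\le\Lambda/\sqrt N. \tag{8}$$
Indeed, contraction replaces $(\psi(P)-\psi(0))F$ by $PF$. This is linear in $P$, and all monomials involved have second moment at most $\Lambda$.

Apply (8) to $\chi$ and to the absolute value. Estimate integrals against $q_\theta$ with fresh simulated Gaussians. Then all the estimates have error at most $\varepsilon/\Lambda$, for any prescribed $\Lambda$. In particular, $\mathbb E_\nu|P|\le3\delta$ on $\mathcal P$. Also $P^*\in\mathcal P$, by (2) with $U=1$ and Lemma 1(3).

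Suppose that an epoch starts with $\|\bar\theta-\theta^*\|\le\eta$, as the first one does. Then $X^*=(\theta^*/\eta,P^*)$ lies in $\mathcal X$, and every iterate $X_t$ has $\|Q_t\|\le2\eta$. The left side of (5) equals $V_t(X^*-X_t)$.

The diameter of $\mathcal X$ is at most some $\Lambda_1$, and the estimates $\hat V_t$ have norm at most $\Lambda_1/\eta$. With step size $\eta/\sqrt T$, the regret bound for projected gradient steps [Zin03] reads
$$\frac1T\sum_t\hat V_t(X^*-X_t)\le\frac{\Lambda_1^2}{\eta\sqrt T}.$$
So the average of $V_t(X^*-X_t)$ is at most $c_1/8$. By Lemma 2, the average of $c_1\|Q_t\|^2/\eta^2+\mathrm{Out}(w_t)/\eta$ is at most $c_1/4$. Hence the new $\bar\theta$ is within $\eta/2$ of $\theta^*$, and some iteration has $\mathrm{Out}(w)\le\eta$. ∎

*Proof of Theorem 2.* Condition (2) is affine invariant, so it survives whitening. Condition (4) always holds, because $P^*\ge1$ wherever $m<1$. Apply Proposition 1 with accuracy $c\varepsilon$ and normalize $q_{\bar\theta}$. By (3), the resulting Gaussian satisfies (1). ∎

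## 4 Reducing the Dimension when the Covariance is Unknown

Now $S$ is an intersection of $k$ halfspaces. Put $\ell=\log k$. Since we may repeat halfspaces, we assume that $k$ exceeds any required constant depending on $\alpha$. The steps of the proof are as follows.

1. In Section 4.1 we state two lemmas about polytopes.
2. In Section 4.2 we describe the tests that grow the subspace $W$.
3. In Sections 4.3 and 4.4 we show that, when the tests pass, almost all of the truncation acts inside $W$.
4. In Section 4.5 we verify (2) and (4) for the marginal on $W$.

### 4.1 Dilations and One-Sided Approximations of Polytopes

For a polytope $L\subseteq\mathbb R^n$ and $z\sim\gamma_0$, define
$$H_2(z)=n-|z|^2,\qquad H_4(z)=(|z|^2-n)^2-4|z|^2+2n,\qquad M_j(L)=\mathbb E[\mathbf 1_LH_j].$$
Let $u(\lambda)=\gamma_0(\lambda L)$. Differentiating the density of $z/\lambda$ gives
$$M_2=u'(1),\qquad M_4=u''(1)+3u'(1).$$

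**Lemma 3 (Dilations).** *Let $L$ be an intersection of at most $k$ halfspaces, and let $m=\gamma_0(L)$.*

1. *$\Gamma(L)\le C\sqrt\ell$, $\ |M_2|\le C\ell$, and $\ |u''(1)|+|M_4|\le C\ell^2$.*
2. *$mM_4\le3mM_2+\kappa(m)M_2^2$. Here $\kappa:[0,1]\to[0,1]$ is a fixed function, bounded away from $1$ on $[\alpha/2,1]$.*
3. *If $m\ge0.999$, then $M_2\ge9(1-m)$ and $M_4\le-6M_2$.*
4. *$m\,\Gamma(L)\le M_2+1$.*

**Lemma 4 (One-Sided Approximation).** *Let $L$ be an intersection of at most $k$ halfspaces with $\gamma_0(L)\ge\alpha/2$. There is a polynomial $P_L\ge0$ of degree at most $\ell^{25}$ such that $P_L\ge1$ outside $L$, and $\int_LP_LU^2\,d\gamma_0\le\ell^{-4}\|U\|^2$ whenever $\deg U\le4$.*

Both lemmas are proved in Appendix A.

Let $L^{-s}$ be obtained from $L$ by moving every constraint inwards by $s$. Let $u_1,\dots,u_k$ be vectors of norm at most one, and let $x,x'$ be $\rho$-correlated. Integrating the surface area bound and applying a union bound give, respectively,
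$$\gamma_0(L\setminus L^{-s})\le Cs\sqrt\ell,\qquad \mathbb P\big(\max_i|\langle u_i,x-x'\rangle|>s\big)\le2k\,e^{-s^2/(4(1-\rho))}. \tag{9}$$

### 4.2 Growing the Subspace

Let $r\ge4$ be a constant depending only on $\alpha$, to be chosen in Lemma 7. Put $D=\lceil\ell^{60}\rceil$. From now on $\Lambda$ denotes quantities of size at most $d^C\exp(C\ell^{61})$. Set
$$\varepsilon'=\frac{\varepsilon}{\log^4(k/\varepsilon)},\qquad\tau=\varepsilon'd^{-C_0}e^{-\ell^{62}}.$$
A quantity is *negligible* if its size is at most $\Lambda\tau$. For a large constant $C_0$, every negligible quantity below is at most $\varepsilon'e^{-\ell^{61}}$.

Given a subspace $W$, write $x=(x_W,x_\perp)$ in orthonormal coordinates. To *test* a weight $G(x_W)$, we estimate the vectors
$$v=\mathbb E_\nu[x\,GF-\nabla(GF)].$$
Here $F$ ranges over the products of a monomial in $x_W$ and a Hermite polynomial in $x_\perp$, of total degree at most $r$. The weight *passes* if every estimate lies within $2\tau$ of $W$.

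> **Algorithm 2.** Estimation under an unknown polytope.
>
> Whiten the data and set $Z=0\in\mathbb R^{d\times d}$. Repeat the following round, with fresh samples each time.
> 1. Let $W$ be spanned by the eigenvectors of $Z$ whose eigenvalues exceed $\tau^2$.
> 2. Test every monomial in $x_W$ of degree at most $D$.
> 3. Run Descent$(\lceil\ell^{25}\rceil,\varepsilon')$ on the samples of $x_W$. Test the weight $G=gw$ of every iteration.
> 4. If a test fails on an estimate $\hat v$, add $\hat v\hat v^{\top}$ to $Z$ and begin a new round.
> 5. Otherwise output the product of the normalized $q_{\bar\theta}$ on $W$ and $\gamma_0$ on $W^\perp$, mapped back to the original coordinates.

Let $\tilde\nu$ be the law under which $x_W$ has the same distribution as under $\nu$, and $x_\perp$ is an independent standard Gaussian.

**Lemma 5 (Number of Rounds).** *With the sample size and running time of Theorem 1, the following holds with probability $99\%$. Algorithm 2 stops, $\dim W\le k$ in every round, and all the estimates used in Proposition 1 are accurate. Moreover, every weight $G$ that passes satisfies*
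$$|\mathbb E_\nu[GF]-\mathbb E_{\tilde\nu}[GF]|\le\Lambda\tau\|F\|\quad\text{for all polynomials $F$ of degree at most }r. \tag{10}$$

*Proof.* Let $W^*$ be the span of the normals of $S$, and let $e\perp W^*$ be a unit vector. The set $S$ is invariant under translation along $e$. Integration by parts therefore gives $\mathbb E_\nu[\partial_ef]=\mathbb E_\nu[f\,s_e]$, where $s_e(x)=e^\top\Sigma^{-1}(x-\mu)$.

Taking $f$ affine shows that $s_e(x)=e^\top\operatorname{Cov}_\nu^{-1}(x-\mathbb E_\nu x)$. So exact whitening would put every $v$ in $W^*$. Whitening to accuracy $\tau_0$ puts every $v$ within $\Lambda\tau_0$ of $W^*$.

Let $K=\lceil Ck\log(\Lambda/\tau)\rceil$. Every coordinate of $v$ is a linear combination of expectations of a monomial times $1$, $\chi(P)$ or $\chi'(P)$. These monomials have degree $O(D)$ in $x_W$ and at most $r+1$ in $x_\perp$. So (8) applies with the present $\Lambda$, as long as $\dim W\le k$. By Markov's inequality, $\mathrm{poly}(K)\Lambda/\tau^2$ samples make the whitening and the first $K$ rounds accurate with probability $99\%$. In particular, every $\hat v$ is within $\tau/\sqrt K$ of both $v$ and $W^*$.

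After $j\le K$ updates, the trace of $Z$ on $(W^*)^\perp$ is at most $\tau^2$. Hence $\dim W\le k$, and
$$\det(I+Z/\tau^2)\le3\,(1+j\Lambda^2/\tau^2)^k.$$
A failing estimate has $\hat v^\top(\tau^2I+Z)^{-1}\hat v\ge2$, so every update at least triples the determinant. Thus there are fewer than $K$ updates.

Finally, $x_j-\partial_j$ raises the Hermite degree in $x_j$ by one. So the coordinates of the vectors $v$ in $W^\perp$ include $\mathbb E_\nu[GF]$ for every product $F$ whose Hermite factor is nonconstant. These products have $\mathbb E_{\tilde\nu}[GF]=0$. For the remaining products the two expectations agree. Expanding a general $F$ gives (10). ∎

### 4.3 A Linear Rigidity Inequality

Fix the last round, in which all tests pass. For the analysis we use coordinates $(y,z)$ in which the *true* Gaussian $\gamma$ is standard. Here $y$ is an affine function of $x_W$, and
$$z=T^{1/2}\big(x_\perp-\mathbb E_\gamma[x_\perp\mid x_W]\big),$$
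where $T$ is the block of $\Sigma^{-1}$ on $W^\perp$. From now on, norms, Hermite projections and unmarked expectations refer to these coordinates.

Under $\tilde\nu$, the law of $z$ given $y$ is $\mathcal N(a(y),I-\Delta)$, where $a$ is affine and $\Delta=I-T$. The algorithm's output is correct on $W^\perp$ exactly when $a$ and $\Delta$ vanish. By (3),
$$\|a\|\le C,\qquad\|\Delta\|_F\le C,\qquad\Delta\preceq(1-c)I.$$
The Brascamp–Lieb inequality gives $\operatorname{Cov}_\nu\preceq\Sigma$, so the negative eigenvalues of $\Delta$ are negligible. Put $J=\operatorname{tr}\Delta$.

Let $S_y=\{z:(y,z)\in S\}$, $m(y)=\gamma_0(S_y)$ and $M_j(y)=M_j(S_y)$. Call $y$ *good* if $m(y)\ge0.999$, and *bad* otherwise.

For a polynomial $F(y,z)$, define its *defect*
$$e_F(y)=\mathbb E_z[\mathbf 1_{S_y}F]-m(y)\,\mathbb E_{z\sim\mathcal N(a(y),I-\Delta)}[F].$$
Then $\mathbb E[Ge_F]=\alpha^*(\mathbb E_\nu-\mathbb E_{\tilde\nu})[GF]$, which is controlled by (10). The choices $F=\langle a,z\rangle$, $H_2$ and $H_4$ give
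$$\begin{aligned}
e_1&=\langle a,\mathbb E_z[z\mathbf 1_{S_y}]\rangle-m|a|^2,\\
e_2&=M_2-m\,(J-|a|^2),\\
e_4&=M_4-m\,\big((J-|a|^2)^2+2\|\Delta\|_F^2-4a^\top\Delta a\big).
\end{aligned}$$

**Lemma 6 (Linear Rigidity).** *Let $G(y)\ge0$ be square integrable, with $|\mathbb E[Ge_j]|\le\xi$ for $j=1,2,4$. Then each of $\mathbb E[G(1-m)]$, $\mathbb E[Gm|a|^2]$ and $J\,\mathbb E[Gm]$ is at most*
$$C\big(\ell^2\,\mathbb E[G\mathbf 1_{\rm bad}]+\xi\big).$$

*Proof.* Write
$$b=\mathbb E[G\mathbf 1_{\rm bad}],\quad o=\mathbb E[G(1-m)],\quad s=\mathbb E[Gm|a|^2],\quad t=\mathbb E[GM_2\mathbf 1_{\rm good}].$$
Bessel's inequality gives $|\mathbb E_z[z\mathbf 1_{S_y}]|^2\le m(1-m)$. The bound on $e_1$ therefore gives $s\le\sqrt{so}+\xi$, so that $s\le o+2\xi$. Since $\Delta\preceq I$, the bound on $e_4$ gives
$$\mathbb E[GM_4]\ge-4s-\xi\ge-4o-9\xi.$$
On the other hand, parts 1 and 3 of Lemma 3 give
$$\mathbb E[GM_4]\le-6t+C\ell^2b,\qquad o\le t/9+b.$$
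Hence $t$, $o$ and $s$ are all at most $C(\ell^2b+\xi)$. Finally, the bound on $e_2$ gives $J\,\mathbb E[Gm]\le t+C\ell b+s+\xi$. ∎

### 4.4 The Truncation Set is Nearly a Cylinder

Lemma 6 is useful only if good fibers exist. We now show that they do, and that they carry almost all of $\nu$.

**Lemma 7 (Cylinder Structure).** *If $r$ is a sufficiently large constant, then $\mathbb E[m(1-m)]\le e^{-\ell^{27}}$.*

*Proof.* All monomials of degree at most $D$ have passed their tests. Hence $\|\Pi_{\le D}e_F\|$ is negligible whenever $\deg F\le r$ and $\|F\|\le\Lambda$. In particular, $\mathbb E e_2$ is negligible. By Lemma 3(1) it follows that $|J|\le C\ell$, and then that $\|e_j\|\le C\ell^2$ for $j=1,2,4$.

**Step 1: the tests hold on typical fibers.** Let $y,y'$ be $(1-1/D)$-correlated. The Hermite expansion of $m$ is part of that of $\mathbf 1_S$. Noise sensitivity therefore gives $\mathbb E(m(y)-m(y'))^2\le C\sqrt{\ell/D}$.

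Let $p$ be a polynomial of degree at most $r$, possibly vector-valued. Split the increment of $mp$ as
$$(m(y)-m(y'))\,p(y)+m(y')\,(p(y)-p(y')).$$
Hölder's inequality and hypercontractivity give
$$\|\Pi_{>D}(mp)\|\le C_r(\ell/D)^{1/8}\|p\|\le\ell^{-7}\|p\|. \tag{11}$$

The same bound holds with $\gamma_0((1+s)S_y)$ in place of $m$, since this is the fiber mass of another polytope. By Lemma 3(1) and Taylor's theorem, for $0<s\le1$,
$$\Big|M_2(y)-\frac{\gamma_0((1+s)S_y)-m(y)}s\Big|\le Cs\ell^2.$$
Taking $s=\ell^{-9/2}$ gives $\|\Pi_{>D}M_2\|\le C\ell^{-5/2}$. The low-degree parts of the defects are negligible, so
$$\|e_2\|\le\ell^{-2},\qquad|\mathbb E[m\,e_4]|\le\|\Pi_{\le D}e_4\|+\|\Pi_{>D}m\|\,\|e_4\|\le1. \tag{12}$$

Let $h_y(z)$ be the density of $\mathcal N(a(y),I-\Delta)$ with respect to $\gamma_0$. Then
$$\|h_y\|^2=\det(I-\Delta^2)^{-1/2}\exp\big(a^\top(I+\Delta)^{-1}a\big),$$
which is bounded wherever $|a(y)|\le C$. The projection $\Pi_{\le r}h_y$, taken in $z$, is a vector-valued polynomial in $y$ of degree at most $r$. By Lemma 1(3), applied to its squared norm, its $L^2$ norm is at most $C_r$.

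The Hermite coefficients of $\mathbf 1_{S_y}-mh_y$ in $z$ are the defects of the Hermite polynomials. Up to degree $r$ in $z$, their parts of degree at most $D$ in $y$ are negligible. Their remaining parts are bounded by (11) and by the noise sensitivity of $S$. Thus
$$\mathbb E_y\|\Pi_{\le r}(\mathbf 1_{S_y}-mh_y)\|^2\le\ell^{-4}. \tag{13}$$

**Step 2: the total loss of variance is bounded.** Put $X=J-|a|^2$. By the definitions of the defects,
$$M_2=mX+e_2,\qquad M_4\ge m(X^2-4|a|^2)+e_4.$$
Substitute these into Lemma 3(2) and take expectations. Using (12) and $\|X\|\le C\ell$, we get
$$\mathbb E\big[(1-\kappa(m))\,m^2X^2\big]\le3|J|+C.$$
For a suitable constant $C'$, the set $Y=\{m\ge\alpha/2,\ |a|\le C'\}$ has measure at least $\alpha/4$. So the left side is at least $c\,(|J|-C'^2)_+^2$. It follows that $|J|\le C$, with a constant that does not depend on $r$.

**Step 3: good fibers exist.** By (12) and (13), a subset of $Y$ of measure at least $\alpha/8$ has $|e_2|\le1$ and $\|\Pi_{\le r}(\mathbf 1_{S_y}-mh_y)\|\le1/\ell$. Fix $y$ in this subset, and put $f=\mathbf 1_{S_y}$.

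Step 2 gives $M_2(y)\le C$, so $\Gamma(S_y)\le C$ by Lemma 3(4). Hence $\|\Pi_{>r}f\|\le Cr^{-1/4}$. Since $\langle1-f,f\rangle=0$,
$$m\,\langle1-f,h_y\rangle=\langle1-f,\ mh_y-f\rangle\le1/\ell+Cr^{-1/4}.$$
The left side is $m$ times the mass of the complement of $S_y$ under $\mathcal N(a(y),I-\Delta)$. By Lemma 1(1), $1-m(y)\le C(1/\ell+r^{-1/4})^c$. We now fix $r$ so that this is at most $10^{-4}$ for all large $k$. Thus $m\ge0.9999$ on a set of measure at least $\alpha/8$.

**Step 4: $a$ and $J$ are very small.** Let $Y'$ be the set of $y$ whose fiber in $S^{-1/\ell}$ has mass at least $0.999$. Step 3, (9) and Markov's inequality give $\gamma_0(Y')\ge\alpha/16$. Put $G=T_\rho\mathbf 1_{Y'}$, where $\rho=1-\ell^{-30}$.

Suppose that $y'\in Y'$ and that passing from $y'$ to $y$ shifts every constraint by at most $1/\ell$. Then $y$ is good. So (9) gives $\mathbb E[G\mathbf 1_{\rm bad}]\le2k\,e^{-\ell^{28}/4}$, and consequently $\mathbb E[Gm]\ge\alpha/20$.

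We also have $\|\Pi_{>D}G\|\le\rho^D\le e^{-\ell^{30}}$. So Lemma 6 applies with $\xi=e^{-\ell^{29}}$. Together with Lemma 1(3), it gives
$$J\le\beta,\qquad\|a\|^2\le\beta,\qquad\text{where }\beta=e^{-\ell^{28}/5}.$$
By (10) with $G=1$, it follows that $|\mathbb E_\nu z|^2\le C\beta$ and $\operatorname{tr}(I-\operatorname{Cov}_\nu z)\le C\beta$.

**Step 5: conclusion.** By the Brascamp–Lieb inequality, the form
$$\mathcal E(f,f')=\mathbb E_\nu\langle\nabla f,\nabla f'\rangle-\operatorname{Cov}_\nu(f,f')$$
is positive semidefinite. Step 4 says that $\sum_j\mathcal E(z_j,z_j)\le C\beta$.

Put $D'=\lceil\beta^{-1/2}\rceil$ and $\psi=\Pi_{\le D'}(\mathbf 1_S-m)$. Every Hermite term of $\psi$ has positive degree in $z$. Divide each term by that degree, and let $\psi_j$ be the derivative of the result in $z_j$. Then
$$\psi=\sum_j(z_j-\partial_{z_j})\psi_j,\qquad\sum_j\|\psi_j\|^2\le\|\psi\|^2,\qquad\sum_j\|\nabla\psi_j\|^2\le D'\|\psi\|^2.$$
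Cauchy–Schwarz for $\mathcal E$ gives
$$\|\psi\|^2=\alpha^*\mathbb E_\nu\psi=\alpha^*\sum_j\big(\mathbb E_\nu z_j\,\mathbb E_\nu\psi_j-\mathcal E(z_j,\psi_j)\big)\le C\sqrt{\beta D'}\,\|\psi\|.$$
Adding the terms of degree above $D'$, we obtain
$$\mathbb E[m(1-m)]=\|\mathbf 1_S-m\|^2\le C\beta D'+C\sqrt{\ell/D'}\le e^{-\ell^{27}}.\qquad∎$$

### 4.5 Analysis of the Algorithm – Proof of Theorem 1

Work on the event of Lemma 5, and consider the last round. The marginal of $\nu$ on $W$ is $m\,q_{\theta^*}$, where $q_{\theta^*}$ is the marginal of $\gamma/\alpha^*$. We verify the hypotheses of Proposition 1 and then bound the error on $W^\perp$.

**The polynomial $P^*$.** Let $L$ be the set of $y$ for which each of the $k$ constraints is violated with probability at most $10^{-3}/k$ over $z$. This is an intersection of at most $k$ halfspaces, and all its points are good. Outside $L$ we have $1-m\ge10^{-3}/k$. So Lemma 7 gives
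$$\mathbb E[m\mathbf 1_{L^c}]\le10^3k\,e^{-\ell^{27}}.$$
In particular, $\gamma_0(L)\ge\alpha/2$.

Take $P^*=\ell^3P_L$, with $P_L$ from Lemma 4. Lemma 1(3) gives $\|P_L\|\le e^{\ell^{26}}$. If $\|U\|=1$ and $\deg U\le4$, Hölder's inequality gives
$$\alpha^*\mathbb E_\nu[P^*U^2]\le\ell^{-1}+C\ell^3e^{\ell^{26}}\big(10^3k\,e^{-\ell^{27}}\big)^{1/4}\le\alpha\delta.$$
This is (2). Moreover, $P^*\ge\ell^3$ at every bad point.

**Condition (4).** Consider an iteration with $\|Q\|\le2\eta$, and put $G=gw$.

Suppose first that $\eta\ge1/\ell$. Lemma 7 gives $\mathbb E[(1-m)\mathbf 1_{\rm good}]\le2e^{-\ell^{27}}$. By Cauchy–Schwarz and Lemma 1, $\mathrm{Out}(w\mathbf 1_{\rm good})\le\delta\eta$. Since $\mathrm{Out}(w\mathbf 1_{\rm bad})\le\mathrm{Out}(wP^*)$, condition (4) follows.

Now suppose that $\eta<1/\ell$. The densities of $q_\theta$ and $q_{\theta^*}$ agree within a factor $e$, except on the set $\{|Q|>1\}$. Under either measure, the integral of $w$ over this set is at most $Ce^{-c/\eta}$. The weight $G$ has passed its test, so Lemma 6 applies with a negligible $\xi$. Using $\mathbf 1_{\rm bad}\le10^3(1-m)$, we get
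$$\mathrm{Out}(w)\le C\,\mathbb E[G(1-m)]+Ce^{-c/\eta}\le C\ell^2\,\mathrm{Out}(w\mathbf 1_{\rm bad})+C\ell^2e^{-c/\eta}+C\xi.$$
The first term on the right is at most $\mathrm{Out}(wP^*)$. The other two add up to at most $\delta\eta$, because $\varepsilon'/2<\eta<1/\ell$ and $k$ is large. So (4) holds again.

**The error on $W$.** Proposition 1 now shows that $\bar\theta$ is within $\varepsilon'$ of $\theta^*$. It also provides an iteration with $\mathbb E_\nu g\ge1/2$ and $\mathrm{Out}(w)\le\varepsilon'$. By the same change of measure, the weight of this iteration satisfies $\mathbb E[G(1-m)]\le C\varepsilon'$.

**The error on $W^\perp$.** For this weight, Lemma 6 gives $J\le C\ell^2\varepsilon'$. The negative eigenvalues of $\Delta$ are negligible, so $\|\Delta\|_F\le C\ell^2\varepsilon'$.

To bound $a$, use Lemma 1(3) and then (10) with $F=\langle a,z\rangle$. Since $\mathbb E[G\langle a,z\rangle]=0$,
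$$c\|a\|^2\le\mathbb E[Gm|a|^2]\le\big|\mathbb E[G\langle a,z\rangle\mathbf 1_{S^c}]\big|+\varepsilon'\|a\|.$$
The quadratic $\langle a,z\rangle$ has norm $\|a\|$. Its absolute value exceeds $C\|a\|\log(1/\varepsilon')$ with probability at most $\varepsilon'^4$. Also $\mathbb E[G\mathbf 1_{S^c}]\le C\varepsilon'$. Splitting the expectation at this threshold gives $\|a\|\le C\varepsilon'\log(1/\varepsilon')$.

Under the output Gaussian, the mean and covariance of $y$ are within $C\varepsilon'$ of $(0,I)$, and the law of $z$ given $y$ is $\mathcal N(a(y),I-\Delta)$. Both errors in (1) are therefore at most $C\varepsilon'(\ell^2+\log(1/\varepsilon'))\le\varepsilon$. ∎

## A Missing Proofs from Section 4

### Proof of Lemma 3

The cases $m=0$ and $m=1$ are immediate. Otherwise, let the facets $F_i$ have outer unit normals $u_i$ and offsets $b_i$. For a face $F$, let $\sigma(F)$ be the integral of the Gaussian density over $F$. Let $o_F$ be the point of its affine hull nearest to the origin, and put $r_F=|o_F|$.

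**Proof of 1.** Under dilation, the facet $F_i$ moves with normal speed $b_i$. Hence $u'(\lambda)=\sum_ib_i\sigma(\lambda F_i)$. Applying the same formula inside each facet gives
$$u''(1)=-\sum_ib_i^3\sigma(F_i)+\sum_{E}\big(b_i\langle o_E,n_i\rangle+b_j\langle o_E,n_j\rangle\big)\sigma(E).$$
The second sum is over the ridges $E=F_i\cap F_j$. The vectors $n_i,n_j$ are the outer unit normals to $E$ within $F_i$ and $F_j$.

In the plane orthogonal to $E$, place $u_i$ at angle $0$, $u_j$ at angle $\omega_E\in(0,\pi)$, and $o_E$ at angle $\phi$. Then $n_i$ and $n_j$ are at angles $\pi/2$ and $\omega_E-\pi/2$. So the coefficient of $\sigma(E)$ is
$$\tfrac12r_E^2\big(\sin2\phi-\sin(2\phi-2\omega_E)\big),$$
which has absolute value at most $r_E^2\omega_E$.

Attach to each face $F$ its outer normal cone. The resulting sets have disjoint interiors. Let $x\in F$, and let $v$ be a normal vector with $|v|\le1/(1+r_F)$. Then $\langle x,v\rangle=\langle o_F,v\rangle\le1$, so the density at $x+v$ is at least $e^{-3/2}$ times the density at $x$. The total Gaussian mass is one, and therefore
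$$\sum_i\frac{\sigma(F_i)}{1+|b_i|}+\sum_E\frac{\omega_E\,\sigma(E)}{(1+r_E)^2}\le C.$$
It follows that the faces with $r_F\le4\sqrt\ell$ contribute at most $C\sqrt\ell$ to $\Gamma(L)$, at most $C\ell$ to $|u'(1)|$, and at most $C\ell^2$ to $|u''(1)|$. There are at most $k^2$ other facets and ridges. Each has $\sigma(F)\le e^{-r_F^2/2}$, so together they contribute at most $C$.

**Proof of 2.** Put $t=\Phi^{-1}(m)$. Ehrhard's inequality gives
$$u''(1)\le-t\,M_2^2/\varphi(t).$$
Take $\kappa(m)=\max\{0,-t\Phi(t)/\varphi(t)\}$. This function is continuous and vanishes for $m\ge1/2$. It is less than $1$ by Mills' inequality.

**Proof of 3.** Here $t\ge3$. Each halfspace has mass at least $m$, so $b_i\ge t$ for all $i$. Isoperimetry and Mills' inequality give
$$M_2\ge t\,\Gamma(L)\ge t\varphi(t)\ge t^2(1-m).$$
Hence $u''(1)\le-t^2M_2$, and $M_4\le(3-t^2)M_2\le-6M_2$.

**Proof of 4.** Let $\bar z=\mathbb E[z\mid z\in L]$. Conditioned on $L$, the variable $b_i-\langle u_i,z\rangle$ is nonnegative and has density at most $1/(2m)$. Its mean is therefore at least $m$. The divergence theorem gives $\sum_iu_i\sigma(F_i)=-m\bar z$. So
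$$m\,\Gamma(L)\le\sum_i\big(b_i-\langle u_i,\bar z\rangle\big)\sigma(F_i)=M_2+m|\bar z|^2\le M_2+1,$$
where the last step is Bessel's inequality. ∎

### Proof of Lemma 4

Write $L=\{x:\langle u_i,x\rangle\le b_i\text{ for all }i\}$ with unit vectors $u_i$. The bound on the mass gives $b_i\ge-C$. Let $D$ be an even integer in $[\ell^{24},2\ell^{24}]$, and put
$$s=\ell^{-10},\qquad\rho=1-\ell^{-22},\qquad R=10\sqrt D.$$
Define
$$f=T_\rho\mathbf 1_{L^{-2s}},\qquad A=\Pi_{\le D}f,\qquad p_i(x)=\Big(\frac{\langle u_i,x\rangle+R}{b_i+R}\Big)^D,$$
$$P_L=2(1-A)^2+2A^2\sum_ip_i.$$
This polynomial is nonnegative and has degree at most $3D$. Outside $L$ some $p_i$ is at least $1$, and so $P_L\ge2(1-A)^2+2A^2\ge1$.

Fix $U$ of degree at most four and norm one. Call a quantity *tiny* if it is at most $e^{-c\ell^2}$. A sum of $k$ tiny quantities is tiny.

We have $f-A=T_{\sqrt\rho}\,\Pi_{>D}T_{\sqrt\rho}\mathbf 1_{L^{-2s}}$. Hypercontractivity gives $\|f-A\|_{1+1/\rho}\le\rho^{D/2}$. Apply Hölder's inequality, using $\|U\|_p\le p^2$ with $p=O(\ell^{22})$. It follows that $\|(f-A)U\|$ is tiny.

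By (9), the integral of $f$ outside $L^{-s}$ is tiny, and so is the integral of $1-f$ over $L^{-3s}$. Since $0\le f\le1$, Cauchy–Schwarz shows that $\int_{(L^{-s})^c}A^2U^2\,d\gamma_0$ is tiny, that $\|AU\|\le2$, and that
$$\int_L(1-A)^2U^2\,d\gamma_0\le C(s\sqrt\ell)^{1/2}=C\ell^{-19/4}.$$

It remains to show that each $\int_LA^2p_iU^2\,d\gamma_0$ is tiny. First consider the points of $L$ with $|\langle u_i,x\rangle|\le R$. At these points $p_i\le1$. At those that lie in $L^{-s}$ we have $p_i\le(1+s/(2R))^{-D}$, which is tiny. By the previous paragraph, this part of the integral is tiny.

The remaining points have measure at most $2e^{-50D}$. On $L$ we have $p_i\le1+(2|\langle u_i,x\rangle|/R)^D$, so $\|p_i\mathbf 1_L\|_4\le2$. Hypercontractivity gives $\|A^2\|_4\le7^D$. By Hölder's inequality, these points contribute at most $C\,7^De^{-12D}$, which is tiny as well. ∎
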